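\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\RM{\mathbb{R}}
\def\CM{\mathbb{C}}
\def\KM{\mathbb{K}}
\def\la{\langle}
\def\ra{\rangle}
\def\lr{\,\lrcorner\,}
\def\dd{\mathrm{d}}
\def\O{\mathrm{O}}
\def\SO{\mathrm{SO}}
\def\U{\mathrm{U}}
\def\Sp{\mathrm{Sp}}
\def\T{\mathrm{T}}
\def\Sym{\mathrm{Sym}}
\def\Ric{\mathrm{Ric}}
\def\X{\mathbf{X}}
\def\eps{\varepsilon}

\newtheorem{epr}{Proposition}[section]
\newtheorem{ath}[epr]{Theorem}
\newtheorem{elem}[epr]{Lemma}
\newtheorem{ecor}[epr]{Corollary}
\theoremstyle{definition}
\newtheorem{ede}[epr]{Definition}
\newtheorem{exe}[epr]{Example}

\title[Twisted Killing tensors and holonomy]{Twisted Killing tensors and holonomy on negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $s$ be the largest power of $2$ smaller than $n$, and let $G$ be a compact Lie group whose Lie algebra has all its simple ideals contained in $\mathfrak{so}(s)$. We show that polynomial maps from $S^{n-1}$ to orbits of $G$ are constant. From a sharper form of this fact we deduce that a $G$-connection over a compact negatively curved $n$-manifold has no non-trivial twisted conformal Killing tensors, and that its frame flow is ergodic exactly when its holonomy group is dense. The analogue of Brin's holonomy conjecture thus holds for all Euclidean bundles of rank at most $s\ge n/2$, a bound which is optimal for infinitely many $n$. We also prove a Bochner theorem for Killing tensors of arbitrary degree, which in dimension $3$ only requires negative Ricci curvature.
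\end{abstract}

\maketitle

\section{Introduction}

Generalized vector cross products were defined and classified by Barberis, Moroianu and Semmelmann \cite{bms}, on the way to a vanishing theorem for Killing $3$-forms in negative curvature. They are the $3$-forms $\tau\ne0$ on $\RM^n$ for which $X\mapsto X\lr\tau$ sends the unit sphere into a single $\O(n)$-orbit. This article deals with polynomial maps of any degree which send the sphere into an orbit of a compact group $G$, and with the tensors on Riemannian manifolds which give rise to them.

Throughout the paper $n\ge3$, and $s$ is the power of $2$ determined by $s<n\le 2s$. In Definition \ref{small} below we call $G$ {\em $n$-small} if each simple ideal of its Lie algebra embeds in $\mathfrak{so}(s)$. For such groups all the maps in question are constant, in every representation (Theorem \ref{alg}). The case of the standard representation of $\O(s)$ is a theorem of Wood \cite{wood}.

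The rest of the paper is devoted to Killing tensors with values in a vector bundle with metric connection. Such a tensor defines a section over the unit tangent bundle which is parallel along geodesics. A Killing form $\omega$ gives the example $X\mapsto X\lr\omega$. Here is what is known about these objects on a compact manifold $M^n$ of negative sectional curvature.

Without twisting, trace-free conformal Killing tensors of positive degree vanish, by Dairbekov and Sharafutdinov \cite{ds}; see also \cite{hms}. Twisted ones do exist, and Guillarmou, Paternain, Salo and Uhlmann \cite{gpsu} identified them as the obstruction in the X-ray problem for connections. The curvature of the bundle enters the Weitzenb\"ock formula with no definite sign, so this formula excludes them only when the degree is large or the bundle is nearly flat. They are also absent for generic connections \cite{cl1}.

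The same tensors govern the ergodicity of frame flows. Brin \cite[Conj.~2.9]{brin} conjectured that the frame flow of $M$ is ergodic whenever the holonomy group is $\SO(n)$. Ergodicity is known for odd $n\ne7$ \cite{bg} and under pinching assumptions \cite{clms}, the strictly $1/4$-pinched case being a recent result of Zhang and Zhang \cite{zz}. For a Euclidean bundle of rank $r$ with full holonomy, Ceki\'c and Lefeuvre \cite{cl2} deduced ergodicity from Wood's theorem when $r$ is at most of order $\sqrt n$. Their work is the closest to ours, and the link between frame flows and polynomial maps on spheres is taken from it.

With no pinching assumption on $M$, and no assumption on the curvature of the connection, we obtain the following:
\begin{itemize}
\item If the structure group is $n$-small, then in every associated bundle all trace-free twisted conformal Killing tensors of positive degree vanish, and all twisted Killing tensors are parallel (Theorem \ref{twisted}).
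\item The frame flow of such a connection is ergodic if and only if the holonomy group is dense, and it is then weakly mixing (Theorem \ref{main}).
\item If $n-1$ is a power of $2$, every conformal Killing $p$-form with $0<p<n$ vanishes (Proposition \ref{forms}).
\end{itemize}

The first two statements cover all Euclidean bundles of rank $r\le s$, hence of rank $r\le n/2$. They fail in rank $s+1$ when $n=2^d+1$ and when $n=4,8,16$ (Example \ref{sharp}). In the other dimensions the ranks $s<r<n$ are left undecided. Since $\SO(n)$ is never $n$-small, we do not settle Brin's conjecture for the tangent bundle itself.

The algebraic part combines Pfister's theorem on sums of squares, used in a related way by Nikolayevsky \cite{nik}, with Kempf's rational Hilbert--Mumford criterion. It reduces the twisted problem to the untwisted one. For the latter we also give a new vanishing result (Theorem \ref{bochner}), based on a logarithmic Bochner formula, which allows some sectional curvatures to be positive. In dimension $3$ it extends Bochner's theorem on Killing vector fields in negative Ricci curvature to Killing tensors of every degree.

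\section{Polynomial maps of constant type}

We write $q(X):=\la X,X\ra$ on $\RM^n$, identify vectors with co-vectors, and extend the scalar product bilinearly to any field containing $\RM$. Let $G$ be a compact Lie group and $W$ a finite-dimensional real representation of $G$. By an {\em invariant} we always mean a homogeneous invariant polynomial of positive degree.

\begin{ede}
A polynomial map $f:\RM^n\to W$ has {\em constant type} if $f(S^{n-1})$ is contained in one $G$-orbit.
\end{ede}

\begin{exe}\label{hopf}
For a generalized vector cross product $\tau$, the map $X\mapsto X\lr\tau$ has constant type with $G=\O(n)$. The identity of $\RM^n$ has constant type for every $G$ acting transitively on $S^{n-1}$. For $n=4,8,16$, the quadratic Hopf map $S^{2s-1}\to S^s$ has constant type with $G=\SO(s+1)$.
\end{exe}

\begin{ede}\label{small}
The group $G$ is {\em $n$-small} if every simple ideal of its Lie algebra is isomorphic to a subalgebra of $\mathfrak{so}(s)$.
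\end{ede}

Tori are $n$-small, and so are $\O(r)$ for $r\le s$, $\U(r)$ for $2r\le s$, and $\Sp(r)$ for $4r\le s$. The class is stable under products, closed subgroups and finite extensions.

Let $\KM$ be the field of fractions of the integral domain $\RM[x_1,\ldots,x_n]/(q)$. Its level is $s$, which gives:

\begin{epr}[Pfister, {\cite[Thm.~3.1.4]{pf}}]\label{pfister}
If $a_1,\ldots,a_s\in\KM$ satisfy $a_1^2+\ldots+a_s^2=0$, then $a_1=\ldots=a_s=0$.
\end{epr}

Let $\mathbf H$ be a reductive algebraic group over $\KM$, not necessarily connected. It is called {\em anisotropic} if every homomorphism $\lambda:\mathbf G_m\to\mathbf H$ defined over $\KM$ is trivial.

\begin{epr}[Kempf, {\cite[Cor.~4.3]{kempf}}]\label{kempf}
Let $w$ be a $\KM$-rational vector in a representation of $\mathbf H$ defined over $\KM$. If all invariants vanish at $w$, then there is a homomorphism $\lambda:\mathbf G_m\to\mathbf H$ defined over $\KM$ with $\lim_{t\to0}\lambda(t)w=0$. In particular $w=0$ if $\mathbf H$ is anisotropic.
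\end{epr}

Kempf states this for connected groups over perfect fields, assuming that $0$ is in the closure of the orbit of $w$ over the algebraic closure. This assumption is equivalent to the vanishing of all invariants, and is unchanged if $\mathbf H$ is replaced by its identity component.

Recall that $G$ is the group of real points of a reductive algebraic group $\mathbf G$ over $\RM$, with the same representations and the same invariants. The invariants of $\mathbf G_\KM$ are the $\KM$-linear combinations of those of $G$.

\begin{elem}\label{aniso}
$(i)$ The orthogonal group of an anisotropic quadratic form over $\KM$ is anisotropic.

$(ii)$ If $G$ is $n$-small, then $\mathbf G_\KM$ is anisotropic.
\end{elem}

\begin{proof}
(i) An action of $\mathbf G_m$ is diagonalizable over $\KM$. If it preserves the form $b$ and $w$ has weight $m\ne0$, then $b(w)=t^{2m}b(w)$ for all $t$. Thus $b(w)=0$, and so $w=0$.

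(ii) The identity component of $G$ has a finite covering $\tilde G$ which is a product of circles and of simply connected simple groups. Since $s\ge2$, the hypothesis gives a homomorphism with finite kernel from $\tilde G$ to a product of copies of $\SO(s)$. This product is anisotropic over $\KM$, by (i) and Proposition \ref{pfister}. A torus isogenous to a split torus is split, so a non-trivial split torus of $\mathbf G_\KM$ would lift to the covering and then map onto a non-trivial split torus of the product. This is impossible.
\end{proof}

We can now state the algebraic result on which the paper rests. The geometric applications will use its first part.

\begin{ath}\label{alg}
Let $G$ be $n$-small and let $f:\RM^n\to W$ be a polynomial map.

$(i)$ If $q$ divides $I\circ f$ for every invariant $I$, then $q$ divides $f$.

$(ii)$ If $f$ has constant type, then $f$ is constant on $S^{n-1}$.
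\end{ath}

\begin{proof}
(i) The class of $f$ modulo $q$ is a vector $w\in W\otimes\KM$ at which all invariants of $\mathbf G_\KM$ vanish. Lemma \ref{aniso} and Proposition \ref{kempf} give $w=0$.

(ii) A polynomial vanishing on the sphere is a multiple of $q-1$. Comparing the terms of highest degree, we get:
\begin{equation}\label{top}
\text{if $\deg F\le m$ and $F|_{S^{n-1}}=0$, then $q$ divides the part of degree $m$ of $F$.}
\end{equation}
Choose $f$ of least degree $k$ with the given restriction to the sphere, and suppose $k>0$. Its leading part $f_k$ is not divisible by $q$, since otherwise we could replace it by $f_k/q$. If $I$ is an invariant, then $I\circ f$ is constant on the sphere, and its part of degree $k\deg I$ is $I\circ f_k$. By \eqref{top}, $q$ divides $I\circ f_k$ for every $I$, which contradicts (i).
\end{proof}

Although $\O(n)$ is not $n$-small, the method still applies to contractions of forms in certain dimensions. Let $z\ne0$ be a null vector over a field containing $\RM$. Choose a null vector $z'$ with $\la z,z'\ra=1$, and set $N:=\{z,z'\}^\perp$. A form $\alpha$ with $z\lr\alpha=0$ can be written $\alpha=\alpha_0+z\wedge\alpha_1$, with $\alpha_0,\alpha_1\in\Lambda^*N$. For every $\O(n)$-invariant $I$ we have
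\begin{equation}\label{screen}
I(\alpha_0+z\wedge\alpha_1)=I(\alpha_0)\ .
\end{equation}
Indeed, the isometries $z\mapsto tz$, $z'\mapsto t^{-1}z'$ fixing $N$ show that the polynomial $I(\alpha_0+tz\wedge\alpha_1)$ does not depend on $t$.

\begin{epr}\label{algforms}
Let $n=s+1$, $0<p<n$ and $\omega\in\Lambda^p\RM^n$. If $q(X)$ divides $I(X\lr\omega)$ for every $\O(n)$-invariant $I$ on $\Lambda^{p-1}\RM^n$, then $\omega=0$.
\end{epr}

\begin{proof}
Take for $z\in\KM^n$ the class of $(x_1,\ldots,x_n)$, and put $\alpha:=z\lr\omega$. The space $N$ is anisotropic. Otherwise $\KM^n$ would contain a totally isotropic plane, which would meet the hyperplane $\KM^s$ non-trivially, against Proposition \ref{pfister}.

By Weyl's first fundamental theorem, the $\O(N)$-invariants on $\Lambda^{p-1}N$ are spanned by complete contractions, and these are restrictions of $\O(n)$-invariants. They therefore vanish at $\alpha_0$, by \eqref{screen}. Lemma \ref{aniso}~(i) and Proposition \ref{kempf} give $\alpha_0=0$, so $q(X)$ divides $X\wedge(X\lr\omega)$.

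The forms with this last property make up an $\O(n)$-submodule of the irreducible module $\Lambda^p\RM^n$. It does not contain $e_1\wedge e_3\wedge\ldots\wedge e_{p+1}$, as one sees by taking $X=e_1+ie_2$. Hence it is zero.
\end{proof}

\section{Killing tensors and curvature}

\subsection{Killing tensors}
Let $(M^n,g)$ be a connected Riemannian manifold with Levi-Civita connection $\nabla$. All objects are smooth, and compact manifolds have no boundary. We view a section $K$ of $\Sym^k\T^*M$ as a homogeneous polynomial of degree $k$ on each tangent space, and keep the notation $q(X)=g(X,X)$. The operator
$$(\dd K)(X):=(\nabla_XK)(X)$$
is a derivation with $\dd q=0$. The tensor $K$ is {\em Killing} if $\dd K=0$, and {\em conformal Killing} if $q$ divides $\dd K$. We call $K$ {\em trivial} if $q$ divides $K$. This is equivalent to the vanishing of the trace-free part of $K$, and also to $K(z)=0$ for all complex null vectors $z$.

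\begin{epr}[\cite{ds}, {\cite[Prop.~6.6]{hms}}]\label{ds}
On a compact manifold with negative sectional curvature, all conformal Killing tensors of positive degree are trivial.
\end{epr}

\subsection{A logarithmic Bochner formula}
We use the conventions $R_{X,Y}=\nabla^2_{X,Y}-\nabla^2_{Y,X}$ and $R(X,Y,Z,T)=g(R_{X,Y}Z,T)$, and we extend all tensors complex linearly.

\begin{ede}
The metric has {\em negative curvature on degenerate planes} if
$$R(z,w,\bar w,\bar z)<0$$
whenever $z=e_1+ie_2$ with $e_1,e_2$ orthonormal, and $0\ne w\in\{e_1,e_2\}^\perp\otimes\CM$.
\end{ede}

This is Brendle's condition PIC1 \cite{brendle}, imposed on $-R$. For $n=3$ we have $R(z,e_3,e_3,\bar z)=\Ric(e_3,e_3)$, so it just means that the Ricci curvature is negative.

\begin{ath}\label{bochner}
On a compact manifold with negative curvature on degenerate planes, all conformal Killing tensors of positive degree are trivial.
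\end{ath}

\begin{proof}
Let $K$ be a conformal Killing tensor of degree $k\ge1$. We work on the bundle $F$ of orthonormal frames $(e_1,\ldots,e_n)$. Let $H_i$ be the horizontal lift of $e_i$, and let $L_{ij}$ be the vertical field along which $\dot e_i=e_j$ and $\dot e_j=-e_i$. All these fields preserve the natural measure on $F$. The indices $a,b$ will run from $3$ to $n$. Put
$$z:=e_1+ie_2,\qquad H:=H_1+iH_2,\qquad W_a:=\tfrac12(L_{1a}+iL_{2a})\ .$$
The derivatives of the frame along the fibers are
\begin{equation}\label{w}
W_az=0,\qquad W_a\bar z=e_a,\qquad W_ae_b=-\tfrac12\delta_{ab}\,z\ .
\end{equation}

Denote by $\partial K_z$ the differential of the polynomial $K$ at $z$, and consider the functions $u:=K(z)$ and $u_a:=\partial K_z(e_a)$ on $F$. We have $Hu=(\dd K)(z)=0$. From \eqref{w} and Euler's formula,
\begin{equation}\label{wu}
W_au=0,\qquad W_a\bar u=\bar u_a,\qquad W_au_b=-\tfrac k2\delta_{ab}\,u\ .
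\end{equation}

Let $\kappa_{ij}:=R(e_i,e_j,e_j,e_i)$. Since $g(z,\bar z)=2$ and $R(z,\bar z,z,\bar z)=4\kappa_{12}$, we obtain
\begin{equation}\label{hor}
H\bar Hu=[H,\bar H]u=-\partial K_z(R_{z,\bar z}z)=-2k\kappa_{12}\,u-\sum_bR(z,\bar z,z,e_b)\,u_b\ .
\end{equation}
We now cancel the last sum by a vertical divergence. The Hermitian matrix
$$h_{ab}:=-R(z,e_b,e_a,\bar z)$$
is positive definite by assumption, so $\sum h_{ab}\bar u_au_b\ge c\sum|u_a|^2$ on $F$ for some constant $c>0$. When $W_a$ is applied to $h_{ab}$, formula \eqref{w} and the skew-symmetries of $R$ show that only the third argument contributes. Thus
$$\sum_aW_ah_{ab}=\tfrac{n-2}2R(z,e_b,z,\bar z)=\tfrac{n-2}2R(z,\bar z,z,e_b)\ .$$
Moreover $h_{aa}=-\kappa_{1a}-\kappa_{2a}$. Together with \eqref{wu} and \eqref{hor}, this yields
\begin{equation}\label{schr}
H\bar Hu+\frac2{n-2}\sum_{a,b}W_a(h_{ab}u_b)=-kVu\ ,
\end{equation}
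where
$$V:=2\kappa_{12}-\frac1{n-2}\sum_a(\kappa_{1a}+\kappa_{2a})\ .$$
The functions $\kappa_{ij}$, $i\ne j$, all have the same mean on a given fiber of $F$. Hence $V$ has mean zero on every fiber.

To take advantage of this we test \eqref{schr} against $1/u$, regularized as in the usual proof of the Poincar\'e--Lelong formula. For $\eps>0$ let
$$\phi:=\frac{\bar u}{|u|^2+\eps},\qquad \rho:=\frac{\eps}{(|u|^2+\eps)^2},\qquad\chi_\eps:=\frac{|u|^2}{|u|^2+\eps}\ .$$
Any complex vector field $Y$ with $Yu=0$ satisfies $Y\phi=\rho\,Y\bar u$. Multiplying \eqref{schr} by $\phi$ and integrating by parts therefore gives
$$\int_F\rho\,\Big(|\bar Hu|^2+\frac2{n-2}\sum_{a,b}h_{ab}\bar u_au_b\Big)=k\int_FV\chi_\eps\ .$$
In the same way, the equation $\sum_aW_au_a=-\frac{k(n-2)}2u$ gives
$$\frac2{n-2}\int_F\rho\sum_a|u_a|^2=k\int_F\chi_\eps\ .$$
Comparing these two identities we find
\begin{equation}\label{ineq}
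c\int_F\chi_\eps\le\int_FV\chi_\eps\ .
\end{equation}

On each fiber, $u$ is an analytic function of the pair $(e_1,e_2)$, which ranges over a connected manifold because $n\ge3$. So on each fiber $u$ is either identically zero or non-zero almost everywhere. Let $M'\subset M$ be the open set over which the second case occurs. As $\eps\to0$, $\chi_\eps$ converges boundedly and almost everywhere to the characteristic function of $F|_{M'}$. The right-hand side of \eqref{ineq} then tends to $0$, and the left-hand side to $c\,\mathrm{vol}(F|_{M'})$. Thus $M'$ is empty, and $K$ vanishes on all null vectors.
\end{proof}

If $K=qK'$ is Killing, then so is $K'$. By induction on the degree we obtain:

\begin{ecor}
On a compact $3$-manifold with negative Ricci curvature, every Killing tensor is a constant multiple of a power of $q$.
\end{ecor}

Products of hyperbolic manifolds show that this fails in dimensions $n\ge4$. Every compact $3$-manifold admits metrics of negative Ricci curvature \cite{gy}. It therefore carries a non-empty $C^2$-open set of metrics whose geodesic flows have no polynomial first integrals other than polynomials in the energy. For generic metrics, compare \cite{km}.

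\section{Twisted Killing tensors and frame flows on negatively curved manifolds}

\subsection{Twisted Killing tensors}
Let $P\to M$ be a principal $G$-bundle with a connection, and let $E:=P\times_GW$. Complex representations are regarded as real ones. The operator $\dd$ is defined on sections of $\Sym^k\T^*M\otimes E$ by the same formula as before. So are the notions of Killing, conformal Killing and trivial tensors, which we now call {\em twisted}.

\begin{ath}\label{twisted}
Let $(M^n,g)$ be compact, with negative sectional curvature or with negative curvature on degenerate planes. Let $E$ be associated with a principal bundle with connection whose structure group is $n$-small.

$(i)$ Every $E$-valued conformal Killing tensor of positive degree is trivial.

$(ii)$ Every $E$-valued Killing tensor is the product of a power of $q$ and a parallel section of $E$.
\end{ath}

\begin{proof}
(i) Let $K$ be such a tensor, of degree $k\ge1$. An invariant $I$ on $W$ defines a parallel polynomial on the fibers of $E$. The composition $I\circ K$ is an untwisted symmetric tensor of degree $k\deg I$, and the chain rule gives
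\begin{equation}\label{chain}
\dd(I\circ K)(X)=\partial I_{K(X)}\big((\dd K)(X)\big)\ .
\end{equation}
The right-hand side is divisible by $q$, so $I\circ K$ is conformal Killing. By Proposition \ref{ds} or Theorem \ref{bochner}, $q$ divides $I\circ K$. As this holds for every $I$, Theorem \ref{alg}~(i), applied on each tangent space, shows that $q$ divides $K$.

(ii) By (i), a Killing tensor of degree $1$ vanishes, and one of degree $k\ge2$ is of the form $qK'$ with $K'$ Killing. Killing tensors of degree $0$ are the parallel sections, and we conclude by induction.
\end{proof}

A $p$-form $\omega$ is a {\em conformal Killing form} \cite{sem} if there are forms $\alpha$ and $\beta$ with
$$\nabla_X\omega=X\lr\alpha+X\wedge\beta,\qquad\forall\ X\in\T M\ .$$
Killing forms correspond to $\beta=0$.

\begin{epr}\label{forms}
Let $(M^n,g)$ be as in Theorem \ref{twisted}, and assume that $n-1$ is a power of $2$. Then every conformal Killing $p$-form with $0<p<n$ vanishes.
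\end{epr}

\begin{proof}
Put $K(X):=X\lr\omega$. For a complex null vector $z\ne0$ we have $z\lr K(z)=0$ and
$$(\dd K)(z)=z\lr(z\wedge\beta)=-z\wedge(z\lr\beta)\ .$$
Let $I$ be an $\O(n)$-invariant on $\Lambda^{p-1}\RM^n$. By \eqref{screen}, $I$ is constant on the line through $K(z)$ with direction $(\dd K)(z)$. Formula \eqref{chain} then shows that $\dd(I\circ K)$ vanishes on null vectors. Thus $I\circ K$ is conformal Killing, hence divisible by $q$, and Proposition \ref{algforms} applies at each point.
\end{proof}

\subsection{Frame flows on negatively curved manifolds}
From now on $M$ is compact with negative sectional curvature, and $\pi:SM\to M$ is its unit tangent bundle. The {\em frame flow} of the connection is the flow on $\pi^*P$ which moves a unit vector by the geodesic flow, and a point of $P$ by parallel transport along the corresponding geodesic. It commutes with $G$ and preserves the measure built from the Liouville and Haar measures.

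For a Hermitian bundle $E$ with unitary connection, let $\X$ denote the covariant derivative of sections of $\pi^*E$ along the geodesic flow. If such a section is the restriction of a twisted tensor $K$, its derivative is the restriction of $\dd K$. A section has {\em degree at most $k$} if it is the restriction of $K_0+\ldots+K_k$, where $K_j$ is a trace-free twisted tensor of degree $j$. We need the following two known results.

\begin{epr}\label{known}
$(i)$ {\rm(\cite[\S2.2]{lef})} If an $L^2$-section $u$ of $\pi^*E$ satisfies $\X u=i\mu u$ with $\mu\in\RM$, then $u$ is smooth.

$(ii)$ {\rm(\cite[\S4]{gpsu})} Let $\Phi$ be a skew-Hermitian endomorphism field of $E$. If $u$ is smooth and $(\X+\Phi)u$ has finite degree, then $u$ has finite degree.
\end{epr}

For $n$-small groups we can give the sharp bound on the degree. This removes the hypothesis on twisted conformal Killing tensors under which the transport equation is treated in \cite{gpsu}.

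\begin{elem}\label{degree}
Let $G$ be $n$-small, let $E$ be associated with a unitary representation of $G$, and let $u$, $\Phi$ be as in Proposition \ref{known}~$(ii)$. If $(\X+\Phi)u$ has degree at most $m$, where $m\ge1$, then $u$ has degree at most $m-1$.
\end{elem}

\begin{proof}
Write $u=K_0+\ldots+K_k$ and suppose that $K_k\ne0$ with $k\ge m$. On each unit sphere, $\dd K_k$ coincides with a polynomial of degree at most $k$. By \eqref{top}, $q$ divides $\dd K_k$. Theorem \ref{twisted} shows that $K_k$ is trivial. Being trace-free, it vanishes, which is a contradiction.
\end{proof}

This leads to the analogue of Brin's conjecture announced in the introduction.

\begin{ath}\label{main}
Let $(M^n,g)$ be a compact manifold with negative sectional curvature, and let $P\to M$ be a principal bundle with connection whose structure group $G$ is $n$-small.

$(i)$ The frame flow on $\pi^*P$ is ergodic if and only if the holonomy group of the connection is dense in $G$.

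$(ii)$ If the frame flow is ergodic, it is weakly mixing.
\end{ath}

\begin{proof}
Suppose that the closure $G'$ of the holonomy group is a proper subgroup. The connection then reduces to $G'$, which gives a continuous surjection $P\to G'\backslash G$ that is constant along horizontal curves. So the flow is not ergodic.

Assume now that the holonomy group is dense. Let $\varphi\in L^2(\pi^*P)$ be an eigenfunction of the flow, with eigenvalue $i\mu$ for the generator. Both statements follow once we show that $\varphi$ is constant. For an irreducible unitary representation $(W,\sigma)$ of $G$ and $\xi\in W$, the formula
$$u(X,p):=\int_G\varphi(X,p\gamma)\,\sigma(\gamma)\xi\,\dd\gamma$$
defines an $L^2$-section of $\pi^*(P\times_GW)$ with $\X u=i\mu u$. It is smooth by Proposition \ref{known}~(i). Lemma \ref{degree}, with $\Phi=-i\mu$ and $m=1$, shows that it comes from a section $K_0$ over $M$. Thus
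$$\nabla_XK_0=i\mu K_0,\qquad\forall\ X\in SM\ .$$
The left-hand side is odd in $X$ and the right-hand side is even, so $K_0$ is parallel. Since the holonomy group is dense, $K_0=0$ when $\sigma$ is non-trivial, and $K_0$ is constant when $\sigma$ is trivial. By the Peter--Weyl theorem, $\varphi$ is constant.
\end{proof}

\begin{exe}\label{sharp}
The identity $K(X)=X$ is a non-trivial Killing tensor with values in $\T M$. Its components in a frame are non-constant invariant functions on $\pi^*P$, where $P$ is the holonomy bundle of $M$. Applying this to compact real, complex and quaternionic hyperbolic manifolds of real dimensions $s+1$, $s+2$ and $s+4$ (the last for $s\ge4$), we see that Theorems \ref{twisted} and \ref{main} fail for the groups $\SO(s+1)$, $\U(\frac s2+1)$ and $\Sp(\frac s4+1)\Sp(1)$.

On compact quotients of the complex, quaternionic and octonionic hyperbolic planes, the Hopf maps of Example \ref{hopf} are equivariant under the holonomy group. They define parallel quadratic tensors with values in bundles of ranks $3$, $5$ and $9$. So both theorems also fail in rank $s+1$ for $n=4,8,16$.
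\end{exe}

\end{document}
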